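\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\LCT}{LCT}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\Ca}{\mathsf C}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\bD}{\mathbf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1:}}

\begin{document}
\title{ACC for log canonical thresholds in positive characteristic}
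\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the ACC for log canonical thresholds and the ACC for numerically trivial pairs in every dimension and every positive characteristic. Neither resolution of singularities nor the minimal model program is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$. Varieties are defined over an algebraically closed field $k$ of characteristic $p$, and $k$ is allowed to vary. We abbreviate the ascending and descending chain conditions to ACC and DCC.

A log pair $(X,\Delta)$ is \textbf{log canonical} if every prime divisor on every normal birational model of $X$ has non-negative log discrepancy. Given an $\R$-Cartier divisor $M>0$, let $\lct(X,\Delta;M)$ be the largest $t$ for which $(X,\Delta+tM)$ is log canonical. Let $\LCT_{n,p}(I,J)$ be the set of these numbers, where $\dim X=n$, the coefficients of $\Delta$ lie in $I\subset[0,1]$, and those of $M$ lie in $J\subset\R_{>0}$.

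\begin{theorem}[ACC for log canonical thresholds]\label{t_lct}
For every $n$ and $p$, and all DCC sets $I$ and $J$, the set $\LCT_{n,p}(I,J)$ satisfies the ACC.
\end{theorem}

In characteristic zero this is Shokurov's conjecture \cite{Sho}. It was proved by de Fernex, Ein and Musta\c t\u a on smooth varieties \cite{dFEM} and by Hacon, McKernan and Xu in general \cite{HMX}; see \cite{HS} for recent work on explicit gaps. With \eqref{t_lct}, the conjecture holds over every algebraically closed field.

The proof in \cite{HMX} relies on resolution of singularities, vanishing theorems, subadjunction and the minimal model program. In positive characteristic each of these is either open or false. To our knowledge, \eqref{t_lct} was known for arbitrary pairs only in dimension at most three; see \cite{Bir} for threefolds with $p>5$. For the related $F$-pure threshold, Sato proved the ACC in fixed embedding dimension \cite{Sat}.

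We deduce \eqref{t_lct} from a statement which does not involve $M$.

\begin{theorem}\label{t_local}
Given $n$, $p$ and a DCC set $I\subset[0,1]$, there is a finite set $I_0\subset I$ as follows. Let $(X,\Delta)$ be a log canonical pair of dimension $n$ with coefficients in $I$. If a component of $\Delta$ contains the centre of a divisor of log discrepancy zero, then its coefficient lies in $I_0$.
\end{theorem}

The same argument gives the global version, which is due to Alexeev for surfaces \cite{Ale} and is \cite[1.5]{HMX} in characteristic zero.

\begin{theorem}[ACC for numerically trivial pairs]\label{t_global}
Given $n$, $p$ and a DCC set $I\subset[0,1]$, there is a finite set $I_0\subset I$ as follows. Let $(X,\Delta)$ be a projective log canonical pair of dimension $n$ with coefficients in $I$. If $K_X+\Delta\equiv0$, then all coefficients of $\Delta$ lie in $I_0$.
\end{theorem}

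The proofs are not effective, and our sets $I_0$ may depend on $p$. We do not extend the results of \cite{HMX} on volumes.

\section{Description of the proof}

There are three main steps.
\begin{itemize}
\item Log discrepancies are governed by finitely many rational cones, uniformly in bounded families, cf.\ \eqref{t_poly}. This replaces resolution.
\item A graded linear series which is closed under the Cartier operator determines a fibration whose generic fibre is birationally bounded, cf.\ \eqref{t_fibre}. This replaces the Mori fibre space.
\item Together these give the ACC for a class of graded algebras, cf.\ \eqref{t_algebra}. Both \eqref{t_local} and \eqref{t_global} follow.
\end{itemize}

\subsection{Sketch of the proof}

Recall Shokurov's method, which is also the starting point of \cite{HMX}. One extracts a divisor $E$ of log discrepancy zero and restricts to it. The divisors on $E$ then have log discrepancies of the form
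\[
\frac{1-\sum b_jk_j}{r},
\]
where the $b_j$ are the coefficients of $\Delta$ and $k_j\ge0$, $r>0$ are integers. When $E$ is bounded, taking degrees gives an equation which the DCC allows to have only finitely many solutions.

We cannot extract $E$ alone. Instead we take the ring of sections of all integral combinations of $K_X$ and the components of $\Delta$, and pass to its associated graded ring along $E$. This ring need not be finitely generated, but it is closed under the Cartier operator. The role of the divisors on $E$ is played by extremal valuations, which we construct by a method of Bergman \cite{Ber}. Closure under the Cartier operator forces their log discrepancies to vanish or to have the form above, cf.\ \eqref{l_facet}. We repeat the restriction until no divisor of log discrepancy zero is left.

To obtain a bounded variety we study orders of vanishing at a generic point. The directions in which they are smallest integrate to a fibration, and the Cartier operator bounds its generic fibre. On this fibre the boundary has bounded support. If the boundary varied along a sequence of counterexamples, some extremal valuation would detect the variation with the wrong sign. This would contradict either the DCC or, by \eqref{t_poly}, log canonicity.

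We prove \eqref{t_poly} by induction, fibring the function field by lines. We move a valuation as far out along each Berkovich line as we can without increasing its log discrepancy. By induction, moving further costs a definite amount. This forces the valuation to have coordinates of bounded degree.

Several ingredients have close antecedents. Canton defined log discrepancies through $p^{-1}$-linear maps \cite{Can}; compare Temkin's seminorm on forms \cite{Tem}. Separating jets by Frobenius is due to Musta\c t\u a and Schwede \cite{MS}. In characteristic zero, the link between fibrations and gaps in orders of vanishing appears in \cite{HK}, \cite{AI} and \cite{FL}. We also use valuation semigroups as in \cite{LM}, MacLane's key polynomials \cite{Mac}, and limits in the spirit of \cite{dFEM}.

\section{Preliminaries}

\subsection{Notation and conventions}

A \emph{function field} is a finitely generated extension of $k$. Throughout, $K$ is a function field of transcendence degree $n$, and $q,Q>1$ are powers of $p$. We write $\one=(1,\dots,1)$. A product of two vector spaces means the span of all products.

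Valuations are trivial on $k$ and, unless we say otherwise, real. A \emph{semivaluation} may take the value $\infty$ on a prime ideal, its kernel. A valuation is \emph{divisorial} if it is a non-negative rational multiple of $\ord_E$, where $E$ is a prime divisor on a normal model of $K$. We count the trivial valuation as divisorial. The initial form of $f$ in the graded ring $\gr_wK$ is denoted $\bar f$. We say that $w$ is \emph{Abhyankar} if $\gr_wK$ has transcendence degree $n$. It is \emph{monomial in} $x=(x_1,\dots,x_h)$ over a subfield $L$ if the $\bar x_j$ are algebraically independent over $\gr_wL$.

\subsection{Forms and discrepancies}

Let $\omega_K=\Omega^n_{K/k}$. A tuple $\xi=(\xi_1,\dots,\xi_n)$ is a $p$-basis of $K$ exactly when $\dlog\xi=\bigwedge d\xi_j/\xi_j$ is non-zero. In this case each $f\in K$ is uniquely
\[
f=\sum_{0\le\alpha_j<q}f_\alpha^q\,\xi^\alpha .
\]
We call the $f_\alpha$ the \emph{components} of $f$. The iterated Cartier operator is $\Ca_q(f\dlog\xi)=f_0\dlog\xi$. It does not depend on $\xi$, see \cite[\S1.3]{BK}.

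\begin{definition}
A \textbf{discrepancy} for a valuation $w$ is a real function $a$ on the non-zero forms such that, for some $q$ and all $f$ and $\eta$,
\[
a(f\eta)=w(f)+a(\eta)\qquad\text{and}\qquad a(\Ca_q\eta)\ge a(\eta)/q .
\]
Here $a(0)=\infty$.
\end{definition}

As $\Ca_q$ fixes $\dlog\xi$, we always have $a(\dlog\xi)\ge0$. We extend $a$ linearly to \emph{$\R$-forms}, that is, formal products $\eta\prod f_j^{c_j}$ with $c_j\in\R$.

A \emph{frame} for $w$ is a $p$-basis $\xi$ whose initial forms are a $p$-basis of $\Frac\gr_wK$. Equivalently, $w(f)=\min w(f_\alpha^p\xi^\alpha)$ for all $f$. Given a frame,
\[
A_w(\eta)=w(\eta/\dlog\xi)
\]
is the smallest discrepancy for $w$, and so it does not depend on the frame. For $w=\ord_E$, a uniformiser and a lift of a $p$-basis of $k(E)$ form a frame, whence $A_w(\eta)=1+\ord_E\eta$. So if $\omega$ is an $\R$-form on $X$ with divisor $-\Delta$, then $A_w(\omega)$ is the log discrepancy of $E$ with respect to $(X,\Delta)$.

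The initial form of $\eta=f\dlog\xi$ is the form $\bar\eta=\bar f\dlog\bar\xi$ on $\Frac\gr_wK$. It is also independent of the frame, and $\Ca_q\bar\eta$ is either zero or the initial form of $\Ca_q\eta$.

\subsection{Abhyankar valuations}

\begin{lemma}\label{l_perturb}
Let $\nu$ be an Abhyankar valuation with arbitrary value group $\Gamma$, and let $\Sigma\subset K^\times$ be finite. There are finitely many positive elements of $\Gamma$ with the following property. If $\ell\colon\Gamma\to\Q$ is a homomorphism which is positive on them, then there are a divisorial valuation $u$, equal to $\ell\circ\nu$ on $\Sigma$, and an isomorphism $\Frac\gr_uK\simeq\Frac\gr_\nu K$ which matches the initial forms of the elements of $\Sigma$.
\end{lemma}
\begin{proof}
Add to $\Sigma$ elements which generate the value group and the residue field. By \cite[1.1]{KK}, $\nu$ is centred at a smooth point of some model, with regular parameters $t_j$ whose values are a basis of $\Gamma$, such that each element of $\Sigma$ is a unit times a Laurent monomial. Let $u$ be the monomial valuation with weights $\ell(\nu(t_j))$.
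\end{proof}

By enlarging $\Sigma$ we may ensure that $u$ and $\nu$ share a frame. We may also ensure that $u|_L=v$, whenever $\nu$ restricts to a divisorial valuation $v$ on a subfield $L$ and $\ell$ fixes $v(L^\times)$. Indeed, $v$ is one of the finitely many extensions of a monomial valuation on a transcendence basis of $L$, and finitely many functions tell these apart.

For example, let $u$ be divisorial and let $\delta$ be a divisorial valuation on $\Frac\gr_uK$. Apply \eqref{l_perturb} to $\nu(f)=(u(f),\delta(\bar f))$, with the lexicographic order. For small rational $\epsilon>0$ we get a divisorial valuation $u_\epsilon$ with
\begin{equation}\tag{$*$}
u_\epsilon(f)=u(f)+\epsilon\delta(\bar f)\quad(f\in\Sigma),\qquad
A_{u_\epsilon}(\eta)\le A_u(\eta)+\epsilon A_\delta(\bar\eta).
\end{equation}
Here $\eta$ is any given $\R$-form, and the inequality holds because $A_\delta(\dlog\bar\xi)\ge0$ for the common frame $\xi$.

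\begin{lemma}\label{l_orth}
Let $u$ be divisorial and let $L$ be a subfield which is algebraically closed in $K$. Every finite dimensional $L$-subspace of $K$ has an orthogonal basis $e_l$, that is, $u(\sum a_le_l)=\min u(a_le_l)$ for $a_l\in L$.
\end{lemma}
\begin{proof}
The completion $\hat L$ is separable over $L$, so $K\otimes_L\hat L$ is a domain. The semivaluation which $u$ induces on it has no kernel, because $\gr K$ has full transcendence degree over $\gr L$. A discretely valued norm on a finite dimensional $\hat L$-space has an orthogonal basis, and any nearby basis is orthogonal.
\end{proof}

\subsection{Charts}

A \emph{chart} over a subfield $L$ is a finitely generated $L$-algebra $R$ with fraction field $K$, together with a $p$-basis $\xi$ of $K$ consisting of units of $R$, such that $R=\bigoplus R^p\xi^\alpha$. Given $\xi$, every finite subset of $K$ lies in a chart. To see this, start with any generators and a $p$-basis of $L$, and invert a common denominator of their components. Inverting an element of a chart gives a chart.

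A chart is regular and $\dlog\xi$ generates its canonical module. No non-zero prime ideal $\mathfrak p$ is closed under taking components, since this would give $\mathfrak p\subset\mathfrak p^q$.

Let $R_\lambda$ be the set of polynomials over $L$ of degree at most $\lambda$ in the generators. Reducing exponents modulo $p$ and iterating, we find an integer $c_R$ such that, for every $q$, the components of an element of $R_\lambda$ lie in $R_{\lambda/q+c_R}$.

\subsection{Bounded data}

An extension $K=L(y_1,\dots,y_s)$ has \emph{complexity} at most $c$ if $s\le c$ and the ideal of relations is generated in degree at most $c$. A function has complexity at most $c$ if it is a quotient of polynomials in the $y_j$ of degree at most $c$. The complexity of a form $f\dlog\xi$ is that of $f$ and $\xi$.

We often consider a sequence of data indexed by $i$, and suppress $i$. We fix a non-principal ultrafilter. Statements about a sequence, including the words \emph{bounded}, \emph{constant} and \emph{limit}, are taken along this ultrafilter. Thus a bounded sequence of integers is constant. We write $a\lesssim b$ for $a=O(b)$.

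We use the standard bounds for polynomial ideals \cite{DS}. An extension is bounded if $s$ and the degree of the variety with coordinates $y$ are bounded. A function $f$ is then bounded if the variety with coordinates $(y,f)$ has bounded degree. The bounded functions form a finitely generated extension $K^\flat$ of the ultraproduct of the fields $L$, of the same transcendence degree as $K/L$. If $n$ is fixed, a bounded $p$-basis of $K$ is a $p$-basis of $K^\flat$. A construction on $K^\flat$ involving finitely many equations, such as a chart or an alteration, gives a bounded construction on $K$.

\section{Extremal valuations}

Let $\Lambda$ be a lattice and let $\KK=K[\Lambda]=\bigoplus Kt^\lambda$. Elements of graded rings are always taken to be homogeneous. A \emph{graded valuation} is a function $w(ft^\lambda)=w(f)+\ell(\lambda)$, where $w$ is a valuation on $K$ and $\ell$ is linear. A \emph{Cartier map} is an additive map of the form
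\[
\phi(ft^{\lambda_0+q\lambda})=(hf)_0\,t^{\lambda_1+\lambda},\qquad h\in K^\times,
\]
which is zero in all other degrees. It satisfies $\phi(x^qy)=x\phi(y)$.

Let $S\subset\KK$ be a graded subring. We call a non-unit $\sigma\in S$ a \emph{test element} if $S[1/\sigma]=R[\Lambda]$, for a chart $R$ in which $h$ is a unit. Suppose that $S$ lies in a finitely generated algebra over a field $L\subset S_0$, and that every element of $\KK$ is a quotient of elements of $S$. Then there is $0\ne c_0\in S$ such that every non-unit multiple $\sigma\neq0$ of $c_0$ is a test element. We may arrange that finitely many given non-zero elements are units of $S[1/c_0]$.

\begin{lemma}\label{l_extremal}
Suppose that $\phi(S)\subset S$ and that $\sigma$ is a test element. Put $v_\sigma(x)=\sup\{j/l\mid x^l\in\sigma^jS\}$. If $f\in S[1/\sigma]$ and $v_\sigma(f)<\infty$, then there is a graded valuation $w$, non-negative on $S$, such that $w(\sigma)=1$, $w(f)=v_\sigma(f)$, and for all $y\in\KK$
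\[
w(y)>0\quad\Longrightarrow\quad w(\phi y)\ge0 .
\]
\end{lemma}
\begin{proof}
Consider functions $v\ge v_\sigma$ on $S[1/\sigma]$, with values in $\R\cup\{\infty\}$, such that
\[
v(x+y)\ge\min(v(x),v(y)),\quad v(xy)\ge v(x)+v(y),\quad v(x^l)=lv(x),
\]
and $v(\sigma^{\pm1})=\pm1$. Call such a function \emph{stable} if $v(y)>0$ implies $v(\phi y)\ge0$.

We check that $v_\sigma$ is stable. If $v_\sigma(y)>0$ then a power of $y$ lies in $S$, so that the conductor $\mathfrak c=\{c\mid cS[y]\subset S\}$ contains a power $\sigma^M$. For $c\in\mathfrak c$ and $z\in S[y]$ we have $c\phi(y)z=\phi(c^qyz^q)\in S$. Thus $\phi(y)\mathfrak c\subset\mathfrak c$. Hence $\sigma^M\phi(y)^l\in S$ for all $l$, and $v_\sigma(\phi y)\ge0$.

Let $v$ be stable and $v(g)<\infty$. Put
\[
v_g(x)=\lim_{l\to\infty}\bigl(v(xg^l)-lv(g)\bigr).
\]
The sequence is non-decreasing, and $v_g\ge v$ is a function of the same kind. It satisfies $v_g(gx)=v(g)+v_g(x)$. Any element which is multiplicative for $v$ in this sense stays so for $v_g$, with the same value.

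We check that $v_g$ is stable. Given $\epsilon>0$, there are arbitrarily large $l$, and integers $j$, such that $z=g^l\sigma^{-j}$ has $0\le v(z)<\epsilon$. If $v_g(y)>0$, then $v(yz^q)>0$ for large $l$. So $v(z\phi y)\ge0$ and $v_g(\phi y)>-\epsilon$.

The supremum of a chain of stable functions is stable. By Zorn's lemma there is a maximal stable $w$ for which $f$ is multiplicative with value $v_\sigma(f)$. By maximality $w_g=w$ whenever $w(g)<\infty$, so that $w$ is a semivaluation on $R[\Lambda]$. If $w(y)=\infty$, then stability applied to $y\sigma^{-qj}$ gives $w(\phi y)=\infty$. So the kernel of $w|_R$ is closed under taking components, and it is zero. Thus $w$ extends to $\KK$.

Finally, given $y\in\KK$ there is $z$ as above with $yz^q\in S[1/\sigma]$ and $0\le w(z)<\epsilon$. So stability extends to $\KK$.
\end{proof}

\begin{lemma}\label{l_discrete}
If $w$ has a discrepancy, then the completion satisfies $[\hat K:\hat K^q]\ge q^n$ for some $q$. If in addition $w$ is discrete, then it is a real multiple of a divisorial valuation.
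\end{lemma}
\begin{proof}
The maps $f\mapsto f_\alpha$ are continuous, so they extend to $\hat K$. Hence the $\xi^\alpha$ are linearly independent over $\hat K^q$. If $w$ is discrete and non-trivial then $\hat K$ is a Laurent series field over the residue field, which must therefore have transcendence degree $n-1$.
\end{proof}

\begin{lemma}\label{l_approx}
Let $w$ be a valuation with a discrepancy $a$. Suppose that $w|_L$ is divisorial and that $w$ is monomial in $x$ over $L$. Given an $\R$-form $\eta$, functions $g_1,\dots,g_r\in K^\times$ and $\epsilon>0$, there is a divisorial valuation $u$, equal to $w$ on $L$ and monomial in $x$ over $L$, such that
\[
|u(g_j)-w(g_j)|<\epsilon\qquad\text{and}\qquad A_u(\eta)<a(\eta)+\epsilon .
\]
\end{lemma}
\begin{proof}
If $w$ is Abhyankar, this follows from \eqref{l_perturb}. In general $w$ is Abhyankar on $L'=L(x)$. If $K/L'$ is transcendental, we will change $(w,a)$ so that some $f$ has value outside $\Q\,w(L'^\times)$. The change will fix $w|_{L'}$ and move $w(g_j)$ and $a(\eta)$ arbitrarily little. We can then replace $L'$ by $L'(f)$, and after finitely many steps $w$ is Abhyankar.

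Choose a chart $R$ over $L'$ in which the $g_j$ are units. Adding to the $g_j$, we may assume that $\eta=\dlog\xi$. For $f\in R$ and $e\ge0$ put
\[
v_e(f)=\sup_{f=\sum f_l}\ \min_l\bigl(w(f_l)-e\deg f_l\bigr),\qquad
\bar v_e(f)=\lim_{l\to\infty}\frac{v_e(f^l)}l .
\]
Then $w-e\deg\le v_e\le\bar v_e\le w$. Merging the terms of degree at least $\deg f$, we may restrict to decompositions with $\deg f_l\le\deg f$. So $\bar v_e(f)$ is continuous in $e$. Taking components term by term gives
\[
v_e(f_0)\ge v_e(f)/q-\beta,\qquad\text{where}\quad\beta=(1-1/q)a(\eta)+c_Re .
\]
Iterating this, starting from $f^{q^l}$, we get $v_e\ge\bar v_e-2\beta$.

Suppose that $\bar v_e=w$ for some $e>0$. Then every $f\in R$ has degree at most $\lambda=(2\beta+2)/e$, modulo an element of value at least $w(f)+1$. So $R_\lambda$ is dense in $R$, and $\hat K$ is finite over $\hat L'$. But then $[\hat K:\hat K^q]=[\hat L':\hat L'^q]<q^n$ for every $q$, contrary to \eqref{l_discrete}.

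By continuity, there are therefore arbitrarily small $e>0$, and $f\in R$, such that $\bar v_e(f)\notin\Q\,w(L'^\times)$. Let $M$ be large. Apply \eqref{l_extremal} to $f$, with
\[
S=\bigoplus_{j\in\Z}\{g\in R\mid v_e(g)\ge j/M\}\tau^{-j},\quad\sigma=\tau,\quad
\phi(g\tau^{-qj})=g_0\tau^{-j+\lceil M\beta\rceil},
\]
and divide the result by $M$. We get a valuation $w'\ge v_e$ such that $w'(f)=\bar v_e(f)$ and $w'(g_0)\ge w'(g)/q-\beta-2/M$ for all $g\in K$. So $w'$ has a discrepancy whose value on $\eta$ is close to $a(\eta)$. Applying $w'\ge w-e\deg$ to units and their inverses shows that $w'=w$ on $L'$ and that $w'(g_j)$ is close to $w(g_j)$.
\end{proof}

\section{Polyhedrality of discrepancies}

Let $L\subset K$ be function fields and let $v$ be a divisorial valuation on $L$ with $v(L^\times)\subset\Z$. A \emph{polyhedron of type $m$} is a set defined by inequalities $\sum a_j\rho_j\ge c$, where the $a_j$ are integers, $|a_j|\le m$ and $c\in v(L^\times)$. Any union of such polyhedra is closed. If $v$ is trivial, they are rational cones, and there are finitely many of them in a given dimension.

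\begin{theorem}\label{t_poly}
Let $\eta\ne0$ be a form and let $g=(g_1,\dots,g_r)$ be non-zero functions. Let $x$ be a possibly empty subtuple of $g$ which is algebraically independent over $L$. Let $\Pi\subset\R\times\R^r$ be the set of vectors $(a(\eta),w(g))$, where $w$ extends $v$, $w$ is monomial in $x$ over $L$, and $a$ is a discrepancy for $w$.
\begin{enumerate}
\item $\Pi$ is a union of polyhedra of type $m$, where $m$ depends only on $p$, $n$, $r$ and the complexity of $K/L$, $\eta$ and $g$.
\item If $(A,\gamma)\in\Pi$ is rational, then some such $w$ is divisorial, with $w(g)=\gamma$ and $A_w(\eta)\le A$.
\end{enumerate}
\end{theorem}
\begin{proof}
We use induction on the transcendence degree $d$ of $K/L(x)$. Here bounded means bounded in terms of the data in (1). Coordinate projections change the type by a bounded amount, so we may add bounded functions to $g$. Thus we may assume that $\eta=\dlog\xi$ for a bounded chart $R$ over $L$ whose generators include the $g_j$, and that $g$ contains a transcendence basis $y_1,\dots,y_d$ of $K/L(x)$. Put $L_j=L(x,y_1,\dots,y_j)$.

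Let $u$ be a divisorial valuation which extends $v$ and is monomial in $x$. We will find a polyhedron of bounded type which contains $(A_u(\eta),u(g))$, which is contained in $\Pi$, and whose rational points satisfy (2). The union of these polyhedra is closed, and it will be stable under increasing the first coordinate. By \eqref{l_approx} it is then equal to $\Pi$. We are free to replace $u$ by a valuation with the same $u(g)$ and no larger $A_u(\eta)$.

\step1 We make $u$ outermost.

Do the following for $j=1,\dots,d$ in turn. Choose $\psi_j\in L_{j-1}[y_j]$ in which $u$ is monomial over $L_{j-1}$. Call a valuation a \emph{$j$-competitor} if it agrees with $u$ on $L_{j-1}$ and on $g$, and it is monomial in $\psi_j$ over $L_{j-1}$.

By induction, the vectors $(a(\eta),w(\psi_j))$ of the $j$-competitors form, after rescaling, a union of polyhedra of some fixed type. Both coordinates are bounded from below, since $a(\eta)\ge0$ and $w(y_j)$ is fixed. So the lexicographic minimum is attained, at a rational point. Replace $u$ by a divisorial valuation which attains it.

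Later replacements do not change $u|_{L_j}$. So the final $u$ minimises $(a(\eta),w(\psi_j))$ among the $j$-competitors, for every $j$.

Let $K'=\Frac\gr_uK$. Choose $\zeta_j\in L_{j-1}[y_j]$ of least degree such that $\bar\zeta_j$ is transcendental over $\gr L_{j-1}$. Clearing denominators, we may assume that $\zeta_j\in R$.

\step2 There is a bounded integer $m_1$ as follows. If $\delta$ is a divisorial valuation on $K'$ which vanishes on $\gr L_{j-1}$ and on $\bar g$, and $\delta(\bar\zeta_j)=-1$, then $A_\delta(\bar\eta)\ge1/m_1$.

Let $V\subset L_{j-1}[y_j]$ be the space of polynomials of degree less than $\deg\zeta_j$. Their initial forms are algebraic over $\gr L_{j-1}$, so $\delta$ vanishes on them. Every polynomial is $\sum a_l\zeta_j^l$ with $a_l\in V$, and there is no cancellation among the initial forms of these terms. In particular $\delta(\bar\psi_j)<0$.

Form $u_\epsilon$ as in $(*)$, equal to $u$ on $L_{j-1}$. Include in $\Sigma$ the functions $g$, $\psi_j$, $\zeta_j$ and an orthogonal basis of $V$, which exists by \eqref{l_orth} applied to $L_j/L_{j-1}$. Then $u_\epsilon=u$ on $V$ and on $g$, and $u_\epsilon(\zeta_j)=u(\zeta_j)-\epsilon$. There is still no cancellation in $\sum a_l\zeta_j^l$. Choose a small $\epsilon$ with $u(K^\times)\subset\epsilon\Z$. Then $u_\epsilon(L_j^\times)\subset\epsilon\Z$.

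Now $K/L_j$ has bounded complexity. Consider the extensions $w$ of $u_\epsilon|_{L_j}$ with $w(g)=u(g)$. By induction the minimum $A$ of $a(\eta)$ over these is attained and lies in $(\epsilon/m_1)\Z$, with $m_1$ bounded. These extensions are $j$-competitors with $w(\psi_j)<u(\psi_j)$, so that $A>A_u(\eta)$. As $A_u(\eta)\in\epsilon\Z$,
\[
A_u(\eta)+\epsilon/m_1\le A\le A_{u_\epsilon}(\eta)\le A_u(\eta)+\epsilon A_\delta(\bar\eta).
\]

\step3 The valuation $u$ has a bounded frame.

Let $\bar R_\lambda\subset K'$ be the span of the initial forms of $R_\lambda$. Put $\bar\Ca_q(f)=\Ca_q(f\bar\eta)/\bar\eta$, so that $\bar\Ca_q(\bar R_\lambda)\subset\bar R_{\lambda/q+c_R}$. For an integer $C$, call a subfield $G\subset K'$ \emph{$C$-small} if for every large $q$ there is $c_q\in K'^\times$ with
\[
c_qG\subset G^q\bar R_{Cq}.
\]
Note that $G(z)=\sum_{l<q}G(z)^qGz^l$. So we have:
\begin{itemize}
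\item[($\dagger$)] If $G$ is $C$-small, and for all large $Q$ there is $c'\neq0$ such that $c'z^l\in G\bar R_{C'Q}$ for $0\le l<Q$, then $G(z)$ is $(C+C')$-small.
\end{itemize}
The field $\Frac\gr L$ is $0$-small. By $(\dagger)$, adjoining $\bar g$ gives an $r$-small field. We show that adjoining $\bar\zeta_1,\dots,\bar\zeta_d$ in turn keeps $C$ bounded.

Suppose that $G$ is the field obtained just before $\bar\zeta_j$, and that it is $C$-small. Fix a large $q$ and put
\[
S=\bigoplus_{\lambda\ge0}G\bar R_\lambda s^\lambda,\qquad
\phi(fs^{q\lambda})=\bar\Ca_q(c_qf)\,s^{\lambda+C+c_R}.
\]
Then $\phi(S)\subset S$. The ring $S$ lies in a finitely generated $G$-algebra, since up to elements of $\gr L$ the initial forms of $R$ are regular on a fixed open subset of the divisor of $u$. So there is a test element $\sigma=s^{qh}(c_qs^{Cq})^hc_0$, and for large $h$ its degree is at most $(C+2)qh$. Apply \eqref{l_extremal} to $\bar\zeta_j$ and scale so that $w(\sigma)=qh$. Then $0\le w(s)\le1$ and $w(c_q)\le q$. Also $w$ vanishes on $G^\times$, and hence on $\gr L_{j-1}$, which is algebraic over $G$.

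Put $C_1=C+c_R+2$ and $D=m_1(2C_1+1)+2$. Suppose that $w(\bar\zeta_j)\le-D$. As $\zeta_j\in R$, we have $w(s)>0$. Given $f\in K'^\times$, choose $\lambda\in\Z$ such that $0<w(fs^{q\lambda}/c_q)\le q$. Applying $\phi$ gives
\[
w(\bar\Ca_qf)\ge-(\lambda+C+c_R)w(s)\ge w(f)/q-C_1 .
\]
So $w|_{K'}$ has a discrepancy with $a(\bar\eta)=2C_1$. Approximating by \eqref{l_approx} and rescaling, we contradict Step 2.

Thus $v_\sigma(\bar\zeta_j)>-D/qh$. So for large $Q$ we have $\bar\zeta_j^{\,l}\sigma^{\lceil QD/qh\rceil}\in S$ for all $0\le l<Q$, and $(\dagger)$ applies with $C'=(C+2)D+1$.

We end with a $C$-small field over which $K'$ is finite. Hence $K'=K'^q\bar R_{(C+1)q}$ for large $q$. Applying the surjective map $\bar\Ca_{q/p}$ gives $K'=K'^p\bar R_{(C+1)p+c_R}$. So $R_{(C+1)p+c_R}$ contains a frame for $u$.

\step4 We construct the polyhedron.

The algebraic closure of $L$ in $K$ has bounded degree. We replace $L$ by this field and $v$ by the restriction of $u$. Now let $\xi$ denote the frame of Step 3, let $J=\eta/\dlog\xi$, and let $z$ be a frame for $v$. Take a bounded chart $R'$ for $\xi$, and a bounded $\lambda\geq1$, such that $R'_\lambda$ is closed under taking components and contains $g^{\pm1}$, $\xi^{\pm1}$, $J^{\pm1}$ and $z$. Let $H$ consist of these functions and an orthogonal basis $e_l$ of $R'_\lambda$. For $h\in H$ write
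\[
h=\sum_{\alpha,l}(a_{h\alpha l}e_l)^p\xi^\alpha,\qquad a_{h\alpha l}\in L .
\]
Let $Z$ be the set of $\rho\in\R^H$ such that
\begin{enumerate}
\item[(i)] $\rho$ is the vector of values of a semivaluation on $L[H^{\pm1}]$ which extends $v$ and is monomial in $x$, and
\item[(ii)] $\rho(h)\le p\,v(a_{h\alpha l})+p\rho(e_l)+\sum\alpha_j\rho(\xi_j)$ for all $h$, $\alpha$ and $l$.
\end{enumerate}
Then $u|_H\in Z$, since $\xi$ is a frame and the $e_l$ are orthogonal. The set $Z$ is closed, since a limit of such semivaluations is another.

Let $v_\rho$ be the monomial extension of $v$ to $L(x)$ with weights $\rho(x)$. We apply quantifier elimination for algebraically closed valued fields \cite[2.1.1]{HHM}. It shows that (i) is a Boolean combination of linear inequalities, with bounded integer coefficients, in $\rho$ and the values $v_\rho(P)$ of finitely many $P\in L[x]$ of bounded degree. So $Z$ is a finite union of polyhedra of bounded type.

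Let $\rho\in Z$ be rational, with denominator $M$. Put $\tilde h=h\tau^{-M\rho(h)}$. Let $B\subset K[\tau^{\pm1}]$ be the ring generated by $\tau$, the $\tilde h$, and the elements $a\tau^{-Mv_\rho(a)}$ for $a\in L(x)^\times$. It is Noetherian, and $\tau$ is not a unit by (i). By (ii), and since $(z,x)$ is a frame for $v_\rho$,
\[
B=\bigoplus_{0\le\alpha_j,l<p}B^p\tilde\xi^\alpha\tau^l .
\]
In particular $f^p\in\tau B$ implies $f\in\tau B$. So the localisation of $B$ at a minimal prime of $\tau$ is a discrete valuation ring with uniformiser $\tau$, and the residues of $\tilde\xi$ are a $p$-basis of its residue field. Restrict its valuation to $K$ and divide by $M$. We get a valuation $w$ with frame $\xi$, which is divisorial by \eqref{l_discrete}. We have $w\ge v_\rho$ on $L(x)$ and $w\ge\rho$ on $H$. Using inverses, we see that $w=v_\rho$ on $L(x)$, $w(g)=\rho(g)$ and $A_w(\eta)=\rho(J)$.

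For an arbitrary $\rho\in Z$, take a limit of these valuations on $R'$. It satisfies $w(f)=\min w(f_\alpha^p\xi^\alpha)$. So its kernel is closed under taking components, and it is a valuation with frame $\xi$. Thus $\{(A,\rho(g))\mid\rho\in Z,\ A\ge\rho(J)\}$ is contained in $\Pi$, and it contains the polyhedron we want.
\end{proof}

\section{Bounded fibres}

\begin{theorem}\label{t_fibre}
Fix $n$. Suppose we are given a sequence of function fields $k_0\subset K$, and finite dimensional $k_0$-subspaces $S_m\subset K$ with $S_mS_{m'}\subset S_{m+m'}$, such that
\begin{enumerate}
\item[(a)] the ratios of elements of $S_m$ generate $K$ for all large $m$, and
\item[(b)] for some $q$ there is a non-zero additive map $\phi\colon K\to K$, with $\phi(f^qg)=f\phi(g)$, such that $\phi(S_{q(m-1)+1})\subset S_m$ for all $m\geq1$.
\end{enumerate}
Then there are real numbers $N\ge1$ and fields $k_0\subset\kappa\subset K$ such that:
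\begin{enumerate}
\item for large $Q$, $S_m$ spans $K$ over $K^Q$ whenever $m\ge(3n+1)NQ$;
\item the ratios of elements of $S_m$ generate $K$ whenever $m\ge(6n+4)N$;
\item $K/\kappa$ is bounded, and if $m=O(N)$ then $\dim_\kappa\kappa S_m$ and the ratios of elements of $\kappa S_m$ are bounded;
\item there are $Q\ge4$, $a=o(NQ)$ and $s_0\in K^\times$ with $s_0\kappa\subset\kappa^QS_a$;
\item if $N$ is unbounded, then $K/\kappa$ is transcendental.
\end{enumerate}
\end{theorem}

Here and below, how large a large $m$ or $Q$ must be may depend on $i$. The constants implied by $\lesssim$ do not.

\begin{proof}
Take a normal projective model $Y$ of $K$. For every sufficiently large divisor $D$, the $k$-spaces $S'_m=S_m\cap H^0(Y,mD)$ satisfy (a) and (b). The number $N$ defined below can only decrease as $D$ grows. So we may assume that $k_0S'_m=S_m$ for $m\le iN$. If $\kappa$ works for $S'$, then $\kappa k_0$ is finite over $\kappa$ by (3), and it works for $S$. Thus we may assume that $k_0=k$ and $S_m\subset H^0(Y,mD)$.

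\step1 Exponents.

Let $\Omega$ be an algebraically closed field of infinite transcendence degree over $K$. We view $S_m\otimes_k\Omega$ as a space of functions on the regular scheme $\mathcal X=\Spec(K\otimes_k\Omega)$, and call them sections of degree $m$. By a point of $\mathcal X$ we mean an embedding $K\to\Omega$ over $k$. The automorphisms of $\Omega$ permute the points transitively. Let $x$ be the inclusion, so that $k(x)=K$. Non-zero elements of $S_m$ are units on $\mathcal X$, and we use them freely to raise degrees.

Fix a $p$-basis $\xi$, which gives coordinates $T=\xi-\xi(y)$ at every point $y$. Order monomials by degree and then lexicographically. The \emph{exponent} of a section is that of its least monomial in $T$. The set $\Gamma_m$ of exponents in degree $m$ does not depend on $y$.

Let $D^{[\alpha]}$ be the Hasse derivatives. Then $\alpha\notin\Gamma_m$ exactly when $D^{[\alpha]}|_{S_m}$ is a $K$-linear combination of smaller ones. If $\alpha_j=0$, then applying $D^{[le_j]}$ to such a relation gives one for $\alpha+le_j$. So $\Gamma_m$ is stable under setting a coordinate equal to zero.

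Put $w_j=\sup\{\alpha_j/m\mid\alpha\in\Gamma_m,\ m\geq 1\}$. This is finite, and $\dim S_m\le\prod(mw_j+1)$. By (a), $0$ and the $e_j$ are exponents. Taking products, we find $m_0$ such that
\begin{equation}\tag{E}
\alpha\in\Gamma_m\qquad\text{whenever}\qquad m\ge2\sum\alpha_j/w_j+m_0 .
\end{equation}
Let $N=\max(1,1/\min w_j)$. By (E), all $\alpha\in[0,Q)^n$ are exponents in degree $m\geq(3n+1)NQ$, for large $Q$. As $K\otimes_{K^Q}\Omega=\Omega[T]/(T_j^Q)$, this gives (1).

For $Q=q^l$ put $\phi_Q=\phi^l$. It extends to sections and maps degree $Q(m-1)+1$ to degree $m$. At every point it is multiplication by a unit, followed by the operator sending $T^{Q\alpha+(Q-1)\one}$ to $T^\alpha$ and the other monomials to zero. Therefore:
\begin{itemize}
\item[(F)] If $f$ has exponent $Q\alpha+(Q-1)\one$ at some point, then $\phi_Qf$ has exponent $\alpha$ there. At any point, $\ord\phi_Qf\ge(\ord f)/Q-n$.
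\end{itemize}

We prove (2). Let $h_0,h_1$ be non-zero elements of some $S_{m'}$, let $m\ge(6n+4)N$ and let $Q$ be large. Choose a basis $b_\alpha$ of $K$ over $K^Q$ in degree $\lceil(3n+1)NQ\rceil$. For $c\neq0$ of suitable degree, the matrices $M_l=(\phi_Q(ch_lb_\alpha b_\beta))$ are invertible, with entries in $S_m$. Let $K_m$ be the field generated by the ratios of $S_m$. The entries of the matrix of multiplication by $h_1/h_0$ are the $Q$th powers of those of $M_0^{-1}M_1$, so they lie in $K_m^Q$. The $Q$th power of this matrix is the scalar $(h_1/h_0)^Q$. So $h_1/h_0\in K_m$.

Call $j$ \emph{short} if $Nw_j$ is bounded, and \emph{long} otherwise. Let there be $d$ short and $b=n-d$ long indices. If $d=0$ then $N=1$, and $\kappa=K$ works, by (E). From now on $d\ge1$.

\step2 A B\'ezout inequality.

Let $f_1,\dots,f_l$ be sections of degree $m$, and let $F$ be a component of codimension $l$ of their zero locus. We claim that for large $M$
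\begin{equation}\tag{B}
\dim\,(S_M\otimes\Omega)|_F\cdot\prod_{j\le l}\frac{\ord_Ff_j}m\lesssim M^{n-l}\prod_{j\le n}w_j .
\end{equation}
The length of $\mathcal O_{\mathcal X,F}/(f)$ is at least $\prod\ord_Ff_j$. Choose sections $e_r$ which generate the steps of a composition series, and sections $h_t$ of degree $M$ which are linearly independent on $F$. The products $f^\beta e_rh_t$, with $0\le\beta_j<\lfloor M/m\rfloor$, are linearly independent. They stay so after we raise their degrees to $(l+2)M$, by a factor depending only on $\beta$ and $r$. This gives (B).

\step3 The fibre through $x$.

For each long $j$ choose a section $f_j$, defined over $K$, whose exponent at $x$ is $l_je_j$ with $l_j\ge(w_j/2)\deg f_j$. Their zero locus $Z$ has dimension $d$ at $x$. Let $\mu=C/N$, where $C$ is a large constant. For a point $y$, let $B_y$ be the common zero locus of all sections $f$ with $\ord_yf\ge\mu\deg f$.

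We claim that some component $F$ of $Z$ through $x$ lies in $B_x$. If not, a section with $\ord_xf\ge\mu\deg f$ cuts $Z$ down to dimension $d-1$ at $x$. The sections with $\ord_xf\ge\deg f/2N$ have an isolated common zero at $x$, so $d-1$ of them cut further down to $x$. Now (B), applied to the point $x$, gives $\mu N^{1-d}\lesssim\prod_{\text{short}}w_j\lesssim N^{-d}$. This is false for large $C$.

Next we claim that for every point $y\in B_x$ and every section $s$ of degree $m$,
\begin{equation}\tag{P}
\ord_xs\lesssim\ord_ys+m/N .
\end{equation}
Let $Q$ be large and put $l=\lfloor Q/(\ord_ys+m/N)\rfloor$. Then $s^l$ has degree at most $NQ$ and order less than $Q$ at $y$. By (E), there is a section $h$ of degree $O(NQ)$ such that $s^lh$ has exponent $(Q-1)\one$ at $y$. By (F), $\phi_Q(s^lh)$ is a section of degree $O(N)$ which does not vanish at $y$. As $y\in B_x$, its order at $x$ is bounded. But this order is at least $l\ord_x(s)/Q-n$, which gives (P).

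Let $y$ be a generic point of $F$ over the algebraic closure of $K$. By (P), $\ord_Ff_j=\ord_yf_j\gtrsim w_j\deg f_j$. So (B) gives
\[
\dim\,(S_m\otimes\Omega)|_F\lesssim(m/N)^d\qquad\text{for large $m$.}
\]
For every $m$ this dimension is at most $(\mu m+1)^n$, because $F\subset B_x$.

It also follows that the $f_j$ vanish on $B_y$, so that $B_y\subset Z$. Now $F$ is the only component of $Z$ through $y$, and $B_y$ has dimension at least $d$ at $y$. So $F$ is the only component of $B_y$ through $y$. By symmetry $B_x$ has only one component through $x$, which is again $F$.

\step4 The field $\kappa$.

Let $\kappa_0$ be the field generated by the Chow coordinates of the closure of $F$ in $Y_\Omega$. It is the field of definition of $F$, see \cite[I.9]{Sam}. By Step 3 it is purely inseparable over both $k(x)$ and $k(y)$, in the sense that it lies in both perfect closures. As $y$ is generic in $F$ over $\kappa_0$, the transcendence degree of $\kappa_0$ is $b$. Hence $x$ is generic in $F$ over $\kappa_0$ as well.

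Fix an integer $m_1$ with $(2n+4)N\le m_1\lesssim N$, and a bounded integer $l>\mu m_1$. For long $j$ we have $l/w_j\le N$, so (E) and (F) show that $le_j\in\Gamma_{m_1}$. Choose sections over $K$ with these exponents at $x$. They vanish on $F$, and they define a complete intersection of multiplicity $l^b$ at $x$. So the $e$th power of the Chow form of $F$ is defined over $K$, for some $e\le l^b$. Therefore $\kappa=\kappa_0^{q_0}\subset K$, for a bounded power $q_0$ of $p$. Since
\[
\dim_\kappa\kappa S_m\le q_0^b\dim\,(S_m\otimes\Omega)|_F,
\]
the bounds of Step 3 hold over $\kappa$. For $m=O(N)$ they bound the dimension of the linear system $\kappa S_m$ and the degree of its image. With (2), this gives (3) and (5).

\step5 We prove (4).

Let $z$ be a $p$-basis of $\kappa$ and put $\zeta_j=1\otimes z_j-z_j\otimes1$. Expand the elements of $S_m\otimes_k\kappa$ in $K[[\zeta]]$ by
\[
s\otimes c\longmapsto\sum_\alpha s\,D^{[\alpha]}(c)\,\zeta^\alpha .
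\]
Define exponents, and numbers $w'_1,\dots,w'_b$, as before. The exponents are stable under setting a coordinate equal to zero, as we see by applying $1\otimes D^{[le_j]}$. They include $0$ and the $e_j$, by (a). So the analogue of (E) holds.

Let $\nu$ be the least long $w_j$, if there is one. Consider the elements of $\zeta$-order at least $\nu m$. All coefficients lie in $\kappa S_m$, so for large $m$ the codimension of these elements over $\kappa$ is
\[
\lesssim(m/N)^d\prod_j\bigl(m\min(w'_j,\nu)\bigr).
\]
Under $\kappa\subset\Omega$ they become sections of order at least $\nu m$ at $x$. By (E) such sections have codimension $\gtrsim(m/N)^d(\nu m)^b$. So $w'_j\gtrsim\nu$ for every $j$.

Hence for large $Q$ some element of degree $a=o(NQ)$ has exponent $(Q-1)\one$. Its image in $K[\zeta]/(\zeta_j^Q)=K\otimes_{\kappa^Q}\kappa$ is
\[
s_0\zeta^{(Q-1)\one}=\sum_{0\le\alpha_j<Q}s_0z^\alpha\otimes z^{(Q-1)\one-\alpha},\qquad s_0\neq0 .
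\]
Comparing coefficients in the basis $z^\beta$ of the second factor, we get $s_0z^\alpha\in\kappa^QS_a$ for all $\alpha$. This is (4).
\end{proof}

\section{ACC for Cartier closed algebras}

Let $k_0\subset K$ be function fields and let $\KK=K[\Lambda]$. Fix $\bK\in\Lambda$, and identify the part of $\KK$ of degree $\bK$ with $\omega_K$. Extend the Cartier operator to a Cartier map by $\Ca_q(\eta x^q)=\Ca_q(\eta)x$.

\begin{definition}\label{d_algebra}
A graded $k_0$-subalgebra $S\subset\KK$ is \textbf{Cartier closed} if
\begin{enumerate}
\item every element of $\KK$ is a quotient of elements of $S$,
\item each $S_\lambda$ has finite dimension over $k_0$, and $S$ lies in a finitely generated $k_0$-subalgebra of $\KK$, and
\item $\Ca_p(S)\subset S$.
\end{enumerate}
Let $\cC\subset\Lambda_\R$ be the closed cone spanned by the degrees of $S$.

A \textbf{boundary} on $S$ is a formal product $\omega=\varepsilon\prod d_j^{-b_j}$ of degree $\bK$, where $0\ne d_j\in S$, $b_j>0$, and $\varepsilon$ is a product of real powers of units of $S$. Thus $\omega$ is an $\R$-form. It is \textbf{log canonical} if $A_u(\omega)\ge0$ for every divisorial $u$ which is trivial on $k_0$. We call $d_j$ \textbf{essential} if $-\deg d_j\notin\cC$.
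\end{definition}

If there is a boundary, then $-\bK\in\cC$. We will often use the following consequence of (1). If $\lambda$ is interior to $\cC$, then for large $t$ every lattice point within a given distance of $t\lambda$ is the degree of a non-zero element of $S$.

\begin{theorem}\label{t_algebra}
Given $n$, $p$ and a DCC set $I\subset(0,1]$, there is a finite set $I_0$ as follows. Suppose that $K$ has transcendence degree at most $n$, that $S$ is Cartier closed, and that $\omega$ is a log canonical boundary with all $b_j\in I$. If $d_j$ is essential, then $b_j\in I_0$.
\end{theorem}

We start with two forms of adjunction.

\begin{lemma}\label{l_adjunction}
Let $\omega$ be a log canonical boundary on a Cartier closed algebra $S$. Suppose that $v=\ord_E$ is trivial on $k_0$ and $A_v(\omega)=0$. Then $\gr_vS\subset k(E)[\Lambda\oplus\Z]$ is Cartier closed, and the initial form of $\omega$ is a log canonical boundary on it. If $d_j$ is essential, then so is $\bar d_j$.
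\end{lemma}
\begin{proof}
Put $v(t^\lambda)=0$. The forms $\eta$ with $A_v(\eta)=0$ have initial forms of a single degree $\bK'$, and we identify these initial forms with the residues in $\omega_{k(E)}$. Computing in a frame which contains a uniformiser, we see that $\Ca_p$ commutes with taking residues. This gives (3) of \eqref{d_algebra}. Condition (1) is clear. Condition (2) holds because the leading coefficients of the elements of a finitely generated algebra are regular on a fixed open subset of $E$.

The initial form of $\omega$ has degree $\bK'$. Let $\delta$ be a divisorial valuation on $k(E)$, trivial on $k_0$. Extend it to $\Frac\gr_vK$ as a monomial valuation, giving the uniformiser weight zero. Then $A_\delta(\bar\omega)$ is the discrepancy of the residue of $\omega$, and it is non-negative by $(*)$. Finally, the new cone projects into $\cC$, which gives the last statement.
\end{proof}

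\begin{lemma}\label{l_facet}
Let $\omega$ be a log canonical boundary on $S$. Let $w\ne0$ be a graded valuation which is non-negative on $S$. Suppose that $q\ge4$, $s_0\in\KK^\times$, and that $w(y)>0$ implies $w(\Ca_q(s_0y))\ge0$. Let $\theta$ be the infimum of the positive values of $w$, and put $\gamma=(q\theta+w(s_0))/(q-1)$.
\begin{enumerate}
\item $w|_K$ has a discrepancy with $0\le a(\omega)=\gamma-\sum b_jw(d_j)$.
\item Suppose that $\theta>0$ and $w(s_0)<q\theta/2$. Then $u=w/\theta$ is divisorial on $K$, and the $k_j=u(d_j)$ are non-negative integers. Either $A_u(\omega)=1-\sum b_jk_j$, or $A_u(\omega)=0$ and all $k_j=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given a form $\eta$ and $\epsilon>0$, choose $x$ with $0<w(\eta x^q/s_0)\le q\theta+\epsilon$. Then $w(\Ca_q\eta)\ge-w(x)$. Letting $\epsilon\to0$ we get
\[
w(\Ca_q\eta)\ge\bigl(w(\eta)-w(s_0)\bigr)/q-\theta .
\]
This says that $a=w+\gamma$ is a discrepancy. Units of $S$ have value zero, which gives the formula for $a(\omega)$. It is non-negative by \eqref{l_approx}.

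In (2) the value group is $\theta\Z$, so $u|_K$ is divisorial by \eqref{l_discrete}. If $\xi$ is a frame, then $A_u(\omega)+\sum b_jk_j=-u(\dlog\xi)$. This is a non-negative integer. As $a(\dlog\xi)\ge0$, it is at most $\gamma/\theta<2$.
\end{proof}

\begin{proof}[Proof of \eqref{t_algebra}]
Suppose not. Then there is a sequence of such data in which $d_1$ is essential and $b_1$ is strictly increasing. By \eqref{l_adjunction} we may assume that $A_u(\omega)>0$ for every non-trivial divisorial $u$ which is trivial on $k_0$. We may assume that $K$ has transcendence degree $n$. Let $b_{\min}=\min I$.

\step1 We pass to a bounded fibre.

Let $\bD=\deg d_1$. As $-\bD\notin\cC$, there is a lattice point $\bL$ in the interior of $\cC$ such that $\bL-\bD$ is not in the interior. The spaces $S_{m\bL}$ satisfy the hypotheses of \eqref{t_fibre}. For (b), take $\phi(f)=\Ca_q(yf)$, where $q$ is large and $0\ne y\in S_{(q-1)(\bL-\bK)}$. We get $N$ and $\kappa$.

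Let $m=\lceil(6n+4)N\rceil$. Choose $0\neq s\in S_{m\bL}$, and a $p$-basis $\xi$ of $K$ in $S_{m\bL}/s$. There is also $0\ne e\in S_{m\bL-\bK}$. Indeed, let $Q$ be large and put $a=\lceil(3n+1)NQ\rceil$. There is $0\neq y\in S$ of degree $\bK+Q(m\bL-2\bK)-a\bL$, and $\Ca_Q(yS_{a\bL})\ne0$ by (1) of \eqref{t_fibre}.

Let $R$ be a bounded chart over $\kappa$, for $\xi$, which contains $V=S_{(n+2)m\bL}/s^{n+2}$. Suppose that $y\in S$ has degree $(1-q)\bK+lm\bL$, where $l\le2q$. Then $\Ca_q(y\xi^\alpha/s^l)\in V$ for $0\le\alpha_j<q$. Recovering a function from its components, we get
\begin{equation}\tag{D}
\frac{y\,(\dlog\xi)^{q-1}}{s^l}\in\sum_\alpha V^q\xi^{-\alpha}\subset R_{Cq},
\end{equation}
where $C$ is bounded. We use this three times.

First take $q=p$ and $y=e^{p-1}$. Then $(e\dlog\xi/s)^{p-1}$ is bounded, and we may assume that it is a unit of $R$. Secondly take $y=e^{q-1}f$, where $f\in S_{lm\bL}$ and $l\le q\le pl$. Increasing $C$, we get
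\begin{equation}\tag{G}
\kappa S_{lm\bL}/s^l\subset R_{Cl}\qquad\text{for all $l\ge1$.}
\end{equation}
Thirdly fix $i$ and let $q\to\infty$. Round the exponents of $\omega^{1-q}$ to integers, and correct the degree by one of finitely many elements of $S$. This gives an element $y$ to which (D) applies. Dividing by $q$, we see that on any normal model the poles of $\dlog\xi/\omega$ are at most $C$ times the common polar divisor of the generators of $R$.

For use in Step 6, choose non-zero $s'\in S_{(m+1)\bL}$, $s''\in S_{(2m-1)\bL}$ and $s_1\in S_{m\bL}$. If $K/\kappa$ is transcendental, take $s_1/s$ transcendental over $\kappa$. We may assume that the bounded functions $s's''/s^3$ and $s_1/s$ are units of $R$.

\step2 The divisor of $\omega$ is bounded.

Let $G$ be a prime divisor on $\Spec R$, with local ring $\mathcal O$. By (G), the ring $\mathcal O\,S[1/s]$ has degree zero part $\mathcal O$. It is preserved by $\Ca_q$, because $\mathcal O=\bigoplus\mathcal O^q\xi^\alpha$ and $\xi\in S[1/s]$. A uniformiser of $\mathcal O$ is a test element. So \eqref{l_extremal} extends $\ord_G$ to a graded valuation to which \eqref{l_facet} applies, with $s_0=1$. Here $\theta=0$ or $\theta=1/r$ for an integer $r$. So $A_{\ord_G}(\omega)$ is zero or of the form $(1-\sum b_jk_j)/r$. Thus $\ord_G(\omega/\dlog\xi)$ is either zero or at most $-\min(1/2,b_{\min})$.

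By \cite{dJ} there is a bounded alteration $Y$ of the projective closure of $\Spec R$, which is smooth and projective over a finite extension of $\kappa$. Fix a bounded very ample divisor $H\ge0$ on $Y$, and use it to measure degrees. Put $\Theta=\dv_Y(\omega/\dlog\xi)$. It has degree zero, and by Step 1 its positive part has bounded degree. By the last paragraph, its support also has bounded degree.

So there are bounded prime divisors $G_1,\dots,G_r$, with $r$ constant, whose union contains $H$, the support of $\Theta$, and the complement of the preimage of $\Spec R$. We identify the $\R$-divisors supported there with $\R^r$. Then $\Theta=\Theta_i$ is a bounded sequence. Let $\Theta_\infty$ be its limit.

\step3 We apply \eqref{t_poly}.

Let $w$ be a valuation of $K$ which is trivial on $\kappa$. Extend it to an algebraic closure of $K$. For $\Psi\in\R^r$, let $w(\Psi)$ be the average of its values on $\Psi$, over the $K$-embeddings of the function field $K_Y$ of $Y$. Then $w(\Psi)\ge0$ if $\Psi\ge0$. The same average for $f\in K_Y$ is $w(\operatorname{Nm}f)/[K_Y:K]$.

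Write each $G_l$ as a difference of very ample divisors. Its value is then a difference of two expressions $\min_aw(f_a)$, with $f_a\in K_Y$ bounded. By Gauss's lemma, the average of such an expression is computed by the coefficients of $\operatorname{Nm}(\sum T_af_a)$. So there is a bounded tuple $g$ in $K^\times$ such that $w(\Psi)=\Psi(w(g))$. Here $\Psi(\gamma)$ is linear in $\Psi$, each $G_l(\gamma)$ is a continuous homogeneous rational piecewise linear function of $\gamma$, and these functions do not depend on $i$.

Let $\Pi$ be the set given by \eqref{t_poly} for $\dlog\xi$, $g$ and the trivial valuation on $\kappa$. It is a finite union of rational cones, and it does not depend on $i$. On $\Pi$ define
\[
\ell_i(A,\gamma)=A+\Theta_i(\gamma),\qquad\ell_\infty(A,\gamma)=A+\Theta_\infty(\gamma).
\]
The values of $\ell_i$ are the numbers $a(\omega)$, so $\ell_i\ge0$. Its zero set is a union of rational cones. By (2) of \eqref{t_poly} and our first reduction, $\ell_i$ vanishes only where $\gamma=0$.

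\step4 We construct extremal valuations.

Let $Q$, $a$ and $s_0\in\kappa S_{a\bL}$ be given by (4) of \eqref{t_fibre}. Then $\phi(y)=\Ca_Q(s_0y)$ preserves the ring $\kappa S$. Choose integers $M\to\infty$ with $Ma\le NQ$. Each $g_j$ is a ratio of elements of $\kappa S_{l\bL}$ with $l=O(N)$. Let $\tilde s$ be the product of these elements, $s$ and $s_1$.

Given $f\in\KK^\times$, choose a test element for $\kappa S$ of the form
\[
\sigma=(\tilde s^{Q}s_0^M)^hc_0,
\]
with $f$ a unit of $\kappa S[1/\sigma]$. We take $\deg c_0\in\Z\bL$ and $h$ large, so that $\deg\sigma=l\bL$ with $l\lesssim NQh$. Apply \eqref{l_extremal} to $f$, and scale so that $w(\sigma)=Qh$. We call $w$ \emph{extremal for $f$}. It has the following properties.
\begin{enumerate}
\item[(i)] $w$ is trivial on $\kappa$. The values $w(s)$, $w(s_1)$ and $|w(g_j)|$ lie in $[0,1]$, and $w(s_0)/Q\le1/M\to0$.
\item[(ii)] If $t>0$ and $w(f)>-t$, then $f^l\sigma^j\in\kappa S$ for some $l>0$ and $0\le j\le lt/Qh$. If moreover $f\in K$, then by (G) its divisor of zeroes on $Y$ has degree $\lesssim t$.
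\end{enumerate}
We apply \eqref{l_facet} to a sequence of extremal valuations. There are two cases.

If $\theta\to0$, then $a(\omega)\to0$. So $(a(\dlog\xi),w(g))$ converges to a point of $\Pi$ at which $\ell_\infty=0$.

Otherwise we call the sequence \emph{discrete}, and (2) of \eqref{l_facet} applies to $u=w/\theta$. The vector $y=(A_u(\dlog\xi),u(g))$ is integral and bounded, so it is constant. The numbers $\ell_i(y)=A_u(\omega)$ lie in a set which satisfies the ACC. Hence $\ell_i(y)\ge\ell_\infty(y)$.

\step5 We show that $\Theta_i$ is constant.

\begin{claim}\label{c_rigid}
Let $\Psi_i\in\R^r$ be a bounded sequence of divisors of elements of $K^\times\otimes\R$, with limit $\Psi_\infty$. Suppose that
\begin{enumerate}
\item $w(\Psi_i)\ge w(\Psi_\infty)$ for every discrete sequence of extremal valuations, and
\item $\Psi_i(\gamma)\ge\Psi_\infty(\gamma)$ whenever $(A,\gamma)\in\Pi$ and $\ell_\infty(A,\gamma)=0$.
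\end{enumerate}
Then $\Psi_i=\Psi_\infty$.
\end{claim}
\begin{proof}[Proof of \eqref{c_rigid}]
Otherwise let $\chi\ne0$ be the limit of $(\Psi_i-\Psi_\infty)/\|\Psi_i-\Psi_\infty\|$. The intersection numbers of the $G_l$ are constant. So $\chi$ is numerically trivial by the Hodge index theorem, and some coefficient $\chi_l$ is positive. Let $u$ be the restriction of $\ord_{G_l}$ to $K$. The vector $u(g)$ is constant, and $u(\Psi_i)$ is the $l$th coefficient of $\Psi_i$. So $u(\chi)=\chi_l$.

Fix a small $\epsilon>0$. As $\epsilon H-\chi$ is ample, there are $f'\in K_Y^\times$ and $j>0$ with $\dv f'\ge j(\chi-\epsilon H)$. Put $f=\operatorname{Nm}f'$ and $j'=j[K_Y:K]$. For all $w$ trivial on $\kappa$,
\[
w(f)\ge j'\bigl(w(\chi)-\epsilon w(H)\bigr).
\]
Taking $w=u$, we see that the zeroes of $f$ have degree at least $j'\chi_l/2$. Now let $w$ be extremal for $f$. By (ii), $w(f)\le-cj'$, where $c>0$ is independent of $i$ and $\epsilon$. As $w(H)$ is bounded, $w(\chi)\le-c/2$ for small $\epsilon$. This contradicts (1) if the sequence is discrete, and (2) if it is not.
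\end{proof}

We apply this to $\Theta_i$. Condition (1) was checked in Step 4, and (2) holds because $\ell_i\ge0$. So $\ell_i=\ell_\infty$. By Step 3, $\ell_\infty$ vanishes only where $\gamma=0$. Thus condition (2) of \eqref{c_rigid} now holds for every sequence $\Psi_i$.

\step6 We show that $N$ is bounded.

Suppose not, so that $m\to\infty$. For $f=s$ and for $f=s_1$, consider
\[
\Psi_i=\frac1m\dv\bigl(fs^m/s'^m\bigr).
\]
The function here is a unit of $R$, by (G) and the end of Step 1. The sequence $\Psi_i$ is bounded, again by (G). If $u=w/\theta$ comes from a discrete sequence, then
\[
u(\Psi_i)=u(s)-u(s')+u(f)/m .
\]
This converges to the constant $u(\Psi_\infty)$. As $u(s)-u(s')$ is an integer and $0\le u(f)/m\to0$, we have $u(\Psi_i)\ge u(\Psi_\infty)$. By \eqref{c_rigid} both sequences are constant. But their difference $\frac1m\dv(s_1/s)$ tends to zero, and it is non-zero by (5) of \eqref{t_fibre}. This is a contradiction.

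\step7 We conclude.

Let $w$ be extremal for $d_1^{-1}$. If $w(d_1)<t$, then by (ii) we have $t'\bL-\bD\in\cC$ for some $t'\lesssim Nt$. By the choice of $\bL$, $t'\ge1$. As $N$ is bounded, $w(d_1)$ is bounded away from zero. By (1) of \eqref{l_facet} so is $\theta$, and the sequence is discrete. By (2) of \eqref{l_facet},
\[
\sum b_jk_j=1-\ell_i(y)=1-\ell_\infty(y),\qquad k_1\ge1 .
\]
The right hand side is constant. So $b_1$ is a constant minus a finite sum of elements of $I$. Such sums satisfy the DCC, so $b_1$ cannot be strictly increasing.
\end{proof}

\section{Proof of theorems}

We may remove $0$ from $I$. Let $(X,\Delta=\sum b_jD_j)$ be a log pair and let $K=k(X)$. Fix a form with divisor $K_X$. Let $\Lambda$ be the free abelian group on symbols $\bK$ and $\bD_j$, and let $D_\lambda$ be the Weil divisor corresponding to $\lambda\in\Lambda$. The sheaf of algebras
\[
\mathcal S=\bigoplus_\lambda\mathcal O_X(D_\lambda)t^\lambda\subset K[\Lambda]
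\]
is preserved by $\Ca_p$, as one checks on the smooth locus. Let $d_j=t^{\bD_j}$.

Suppose that $K_X+\Delta\sim_\R0$ on some open set. Then $\bK+\sum b_j\bD_j$ is a real combination of elements $\lambda$ for which $D_\lambda$ is principal there. This gives an $\R$-form $\omega=\varepsilon\prod d_j^{-b_j}$ with divisor $-\Delta$ on that open set.

\begin{proof}[Proof of \eqref{t_local}]
Let $v=\ord_E$ have log discrepancy zero and centre $Z\subset D_1$. Let $S$ be the stalk of $\mathcal S$ at the generic point of $Z$. The graded pieces of $\gr_vS$ are finite dimensional over $k_0=k(Z)$. As in the proof of \eqref{l_adjunction}, $\gr_vS$ is Cartier closed and the initial form of $\omega$ is a boundary. It is log canonical, since the valuations $u_\epsilon$ used there are centred on $X$ when $\delta$ is trivial on $k_0$.

Suppose that $\bar d_1$ is not essential. Then for arbitrarily large $l$ there is $y\in S$ with $\deg\bar y=-l\deg\bar d_1+o(l)$. Multiply $d_1^ly$ by $o(l)$ factors from a fixed finite subset of $S$, so that its degree in $\Lambda$ becomes zero. We get $f\in\mathcal O_{X,Z}$ with $\ord_{D_1}f\ge l$ and $v(f)=o(l)$. But $\ord_{D_1}$ is bounded above on $\mathcal O_{X,Z}$ by a divisorial valuation with centre $Z$. By Izumi's theorem \cite{Ree}, it is therefore at most a constant times $v$, a contradiction.

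So $\bar d_1$ is essential, and we apply \eqref{t_algebra}.
\end{proof}

\begin{proof}[Proof of \eqref{t_lct}]
We first check that $c=\lct(X,\Delta;M)$ is computed by a divisor. We may assume that $X$ is affine, $-\Delta=\dv\omega$ and $M=\dv f$, with $f\in K^\times\otimes\R$. Apply \eqref{t_poly} over $k$, where $g$ contains generators of $\mathcal O(X)$ and the factors of $f$ and $\omega/\eta$. The valuations centred on $X$ give a finite union of rational cones, on which $a(\omega)$ and $w(f)$ are linear and non-negative. So the infimum of $a(\omega)/w(f)$ is attained on a rational ray, and hence by a divisor $E$. Then $E$ has log discrepancy zero for $(X,\Delta+cM)$, and its centre lies in a component of $M$.

Now suppose that $c_1<c_2<\cdots$ belong to $\LCT_{n,p}(I,J)$. The numbers $b+c_ih$, with $b\in I\cup\{0\}$ and $h\in J\cup\{0\}$, form a DCC set. By \eqref{t_local} there are $b_i\in I\cup\{0\}$ and $h_i\in J$ such that $b_i+c_ih_i$ takes only finitely many values. Passing to a subsequence, we may assume that $b_i$ and $h_i$ are non-decreasing. Then $b_i+c_ih_i$ is strictly increasing, a contradiction.
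\end{proof}

\begin{proof}[Proof of \eqref{t_global}]
First suppose that $K_X+\Delta\sim_\R0$. Then $S=H^0(X,\mathcal S)$ is Cartier closed over $k_0=k$, and $\omega$ is a log canonical boundary. Every $d_j$ is essential, since $D_j$ has positive degree. So \eqref{t_algebra} applies. This covers the case $k=\overline{\mathbb F}_p$, where numerically trivial line bundles are torsion.

In general, spread out $(X,\Delta)$ over a finitely generated $\overline{\mathbb F}_p$-algebra $B\subset k$. We may assume that $k$ is the algebraic closure of $\Frac B$. After localising $B$, the closed fibres are numerically trivial log pairs with the same coefficients. It suffices to show that one of them is log canonical.

Suppose not, and choose closed points of $\Spec B$ converging to the generic point. Then $k$ embeds in the ultrapower of $\overline{\mathbb F}_p$, so every function on $X$ specialises to almost all of these fibres. We may assume that the fibres fail to be log canonical on a fixed affine open set $U$, on which $-\Delta=\dv\omega$. Let $R$ be a chart over $k$, with $p$-basis $\xi$. Let $g$ contain generators of $\mathcal O(U)$ and of $R$, and the factors of $\omega/\dlog\xi$.

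By \eqref{t_poly} the sets $\Pi$ of the fibres are constant. So a single rational vector $(A,\gamma)$ witnesses the failure of log canonicity on all of them. Let $u_i$ be divisorial valuations on the fibres with $u_i(g)=\gamma$ and $A_{u_i}(\dlog\xi)\le A$. Their limit is a semivaluation $w$ on $R$ such that
\[
w(f_0)+A\ge(w(f)+A)/p .
\]
Its kernel is closed under taking components, so $w$ is a valuation. It has a discrepancy with $a(\dlog\xi)=A$. By (2) of \eqref{t_poly}, $(X,\Delta)$ is not log canonical, a contradiction.
\end{proof}

\end{document}
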